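\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{question}[theorem]{Question}

\newcommand{\F}{\mathbb F_2}
\newcommand{\inv}{\operatorname{inv}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{The Main Gap theorem does not extend to uncountable theories}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
By Shelah's Main Gap theorem, a countable first order theory has the
maximal number of models in every uncountable cardinal, unless it is
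superstable, shallow and has neither DOP nor OTOP. In that case it has few
models. It has long been asked whether countability is needed.

We show that it is. For every infinite $\lambda$ and every $n\geq3$ we
construct, in ZFC, a complete theory of cardinality $2^\lambda$ which is
superstable, shallow and has neither DOP nor OTOP. It has
$|\beta|+\aleph_0$ models in $\aleph_\beta$ when
$2^\lambda\leq\aleph_\beta<\lambda^{+n}$, and $2^\mu$ models in every
$\mu\geq2^\lambda+\lambda^{+n}$. Under CH this gives a theory of
cardinality $\aleph_1$ with countably many models in $\aleph_2$ and
$2^\mu$ models in every $\mu\geq\aleph_3$.

The proof places a failure of higher dimensional amalgamation, of the kind
found by Hart and Shelah, inside an elementary class. Their construction
has to omit a type. We allow the type to be realized, and arrange that
realizing it trivializes the model.
\end{abstract}

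\maketitle

\section*{Introduction}

In 1965 Morley proved that a countable first order theory which is
categorical in one uncountable cardinal is categorical in all of them.
Shelah removed the countability assumption in \cite{Sh31}: for an arbitrary
theory $T$, categoricity in one cardinal above $|T|$ implies categoricity
in all cardinals above $|T|$. He then turned from categoricity to the
number of models.

\begin{definition}
For a complete first order theory $T$ and a cardinal $\mu$, let $I(\mu,T)$
be the number of isomorphism types of models of $T$ of cardinality $\mu$.
\end{definition}

The main result of his book \cite{Shc} is the following.

\begin{theorem}[Shelah's Main Gap]\label{maingap}
Let $T$ be a countable complete theory.
\begin{enumerate}
\item If $T$ is not superstable, or has DOP, or is deep, or has OTOP, then
$I(\mu,T)=2^\mu$ for every uncountable $\mu$.
\item Otherwise $I(\aleph_\alpha,T)<\beth_{\omega_1}(|\alpha|+\aleph_0)$
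for every $\alpha$.
\end{enumerate}
\end{theorem}

In particular, having fewer than the maximal number of models in a single
uncountable cardinal implies a structure theorem in all of them. The
possible spectra of countable theories were later listed in \cite{HHL}.

The extension of Theorem~\ref{maingap} to uncountable theories is one of
the old open problems of classification theory, see \cite{Sh702}. It can be
made precise in more than one way. The direct transcription, with a
generous upper bound, reads as follows.

\begin{conjecture}[Main Gap for arbitrary theories]\label{conj}
Let $T$ be a complete theory. Say that $T$ \emph{has few models} if there
is an ordinal $\gamma$ such that
$I(\aleph_\alpha,T)\leq\beth_\gamma(|\alpha|+|T|)$ for all $\alpha$.
\begin{enumerate}
\item[(a)] If $T$ is superstable, shallow and has neither DOP nor OTOP,
then $T$ has few models.
\item[(b)] Either $I(\mu,T)=2^\mu$ for all $\mu>|T|$, or $T$ has few
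models.
\end{enumerate}
\end{conjecture}

Our main result is a theorem of ZFC.

\begin{theorem}\label{main}
For every infinite cardinal $\lambda$ and every $1\leq n<\omega$ there is a
complete theory $T=T_{\lambda,n}$ of cardinality $2^\lambda$ such that for
every $\mu=\aleph_\beta\geq2^\lambda$,
\[
I(\mu,T)=
\begin{cases}
|\beta|+\aleph_0&\text{if }\mu<\lambda^{+n},\\
2^\mu&\text{if }\mu\geq\lambda^{+n}.
\end{cases}
\]
If $n\geq3$, then $T$ is superstable, shallow and has neither DOP nor OTOP.
\end{theorem}

In the second case an arbitrary binary relation on $\mu$ is recovered, up
to isomorphism, from a model of $T$. So the four classical dividing lines
do not yield a structure theory for uncountable theories, even in large
cardinals. Concerning the numerical dichotomy we obtain:

\begin{corollary}\label{cor}
\noindent
\begin{enumerate}
\item Suppose $2^\lambda<\lambda^{+\omega}$ for some infinite $\lambda$.
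Then for every $k<\omega$ there is a complete theory $T$ with fewer than
$|T|$ models in each of $|T|,|T|^+,\dots,|T|^{+k}$, and with $2^\mu$ models
in every $\mu>|T|^{+k}$.
\item Under GCH both parts of Conjecture~\ref{conj} fail, for theories of
cardinality $\aleph_1$. Part \textup{(b)} still fails if ``$\mu>|T|$'' is
replaced by ``$\mu>\beth_k(|T|)$'', for any fixed $k<\omega$.
\end{enumerate}
\end{corollary}

The hypothesis of (1) is mild. It holds with $\lambda=\aleph_0$ under CH
and under PFA. It holds at singular strong limit cardinals if $0^\#$ does
not exist, by Jensen's covering theorem, and at those above a strongly
compact cardinal, by Solovay's theorem.

Two things are not proved here. We do not know whether the hypothesis of
Corollary~\ref{cor}(1) can be dropped. We also do not decide the eventual
version of (b), in which $2^\mu$ models are required only for all
sufficiently large $\mu$. Our examples show that a proof of that version
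needs new dividing lines and a threshold of at least $|T|^{+\omega}$.

\section*{Dividing lines, excellence and earlier examples}

We refer to \cite{Shc} for superstability, the dimensional order property
(DOP), depth and $\aleph_\epsilon$-saturation. These notions enter only
through Fact~\ref{many} below. The remaining dividing line is the omitting
types order property.

\begin{definition}
A theory $T$ has \emph{OTOP} if there is a type $q(\bar x,\bar y,\bar z)$
in finitely many variables with the following property. For every cardinal
$\mu$ and every $R\subseteq\mu\times\mu$ there are $M\models T$ and tuples
$\langle\bar a_\alpha\mid\alpha<\mu\rangle$ in $M$ such that $M$ realizes
$q(\bar x,\bar a_\alpha,\bar a_\beta)$ iff $(\alpha,\beta)\in R$.
\end{definition}

The following non-structure theorems hold in languages of any size. We use
them only in Section~\ref{s:lines}. The computation of $I(\mu,T)$ is
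self-contained.

\begin{fact}\label{many}
Let $T$ be a complete theory.
\begin{enumerate}
\item \textup{(\cite[Ch.~VIII]{Shc})} If $T$ is not superstable,
$T_1\supseteq T$ is consistent and $\mu>|T_1|$, then the models of $T_1$ of
cardinality $\mu$ have $2^\mu$ non-isomorphic reducts to the language
of~$T$.
\item \textup{(\cite[Ch.~X]{Shc})} If $T$ is superstable and has DOP or is
deep, then $T$ has $2^\mu$ non-isomorphic $\aleph_\epsilon$-saturated
models in every sufficiently large $\mu$.
\item \textup{(\cite{GrSh})} Suppose $|T|\leq\kappa$, and some formula
$\psi(\bar y,\bar z)\in L_{\kappa^+,\omega}$ linearly orders arbitrarily
long sequences of finite tuples in models of $T$. Then $I(\mu,T)=2^\mu$ for
all $\mu>\kappa$.
\end{enumerate}
\end{fact}

The notion behind the structure half of Theorem~\ref{maingap} is
\emph{excellence} \cite{Sh87}: existence and uniqueness of independent
amalgams in every finite dimension. Grossberg and Kolesnikov \cite{GrKo}
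studied it in abstract elementary classes. There, properties in dimension
$n+1$ are traded for properties in dimension $n$ in larger cardinals.
Excellence also underlies the categoricity theorems of Shelah and Vasey
\cite{ShVa}. For the present state of the categoricity conjecture see
\cite{OA1,OA2}.

As is pointed out in \cite{GrKo}, the elementary and non-elementary cases
look very different. For a countable superstable theory without DOP,
dimension two controls all dimensions, and excellence is equivalent to the
failure of OTOP \cite[Ch.~XII]{Shc}. For $L_{\omega_1,\omega}$ no finite
dimension is enough.

\begin{fact}[Hart and Shelah \cite{HaSh}; see also \cite{BaKo}]
For every $k<\omega$ there is a sentence of $L_{\omega_1,\omega}$ which is
categorical in $\aleph_0,\dots,\aleph_k$ and has $2^\mu$ models in every
sufficiently large $\mu$.
\end{fact}

Shelah and Villaveces \cite{ShVi} lifted this example to the successors of
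an arbitrary $\lambda$, using a sentence of $L_{(2^\lambda)^+,\omega}$ and
an assumption like that of Corollary~\ref{cor}(1). These two papers are the
closest earlier work. From \cite{HaSh} we take torsors under groups of
finitely supported functions. From \cite{ShVi} we take the idea of using
$\lambda$ such torsors at once, at the price of a language of size
$2^\lambda$. Storing information in a coset of a dense subgroup of a
profinite group is the idea of the standard examples of OTOP; compare
\cite{HrSh}. That omitting types behaves badly in uncountable superstable
theories was shown by Newelski \cite{Ne}.

The examples of \cite{HaSh,ShVi} are not elementary classes. By the theorem
of \cite{Sh31} they cannot be, and their first order theories are unstable.
Two ingredients are, as far as we know, new. First, the evaluation of a
finitely supported function, which causes the instability, is not part of
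our language. It affects only the set of types that a model omits. Second,
a model containing a function of infinite support is forced to realize all
of those types.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The theories and their basic models}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{notation}
Fix an infinite cardinal $\lambda$ and $1\leq n<\omega$. All vector spaces
are over $\F$. Let $\Gamma$ be the space of all functions $\lambda\to\F$.
For $m<\lambda$ let $e_m\in\Gamma$ be the characteristic function of
$\{m\}$. The $e_m$ are linearly independent, so we may fix a linear map
\[
\phi:\Gamma\to\F\quad\text{such that}\quad
\phi(e_m)=1\text{ for all }m<\lambda.
\]
Let $H=\ker\phi$. Then $|H|=2^\lambda$ and $\Gamma=H\cup(H+e_0)$.
\end{notation}

We work in many-sorted logic; see Remark~\ref{onesorted}. A function with
values in $\Gamma$ is represented by $\lambda$ predicates, one for each
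coordinate.

\begin{definition}\label{base}
A \emph{base} is a structure $B$ with four sorts $U,Z,G,V$, maps
$\delta:Z\to G$, $f:G\to V$ and
$\chi=\langle\chi_m\mid m<\lambda\rangle:V\to\Gamma$, and constants
$v_h\in V$ for $h\in H$, subject to the following axioms.
\begin{enumerate}
\item[B1] $U$ and $Z$ are infinite sets, and $G$ and $V$ are vector spaces.
\item[B2] The family $\langle\delta(z)\mid z\in Z\rangle$ is linearly
independent.
\item[B3] The maps $\chi$ and $h\mapsto v_h$ are linear, and
$\chi(v_h)=h$.
\item[B4] The family $\langle f(g)\mid g\in G\rangle$ is linearly
independent modulo the subspace $N=\{v_h\mid h\in H\}$.
\end{enumerate}
Let $G_0$ be the span of $\delta[Z]$. An element of $G$ has \emph{weight}
$k<\omega$ if it is the sum of $k$ distinct elements of $\delta[Z]$.
\begin{enumerate}
\item[B5] If $g$ has weight $k$, then $\chi(f(g))=e_0+e_{k+1}$. If
$g\notin G_0$, then $\chi(f(g))=e_0$.
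\end{enumerate}
\end{definition}

These conditions are first order. B4 says, for each $h$ and each $k\geq1$,
that no sum of values of $f$ at $k$ distinct arguments equals $v_h$. B5 is
checked one coordinate at a time. It says that $\chi_0(f(g))=1$, that
$\chi_{k+1}(f(g))=1$ iff $g$ has weight $k$, and that $\chi_m(f(g))=0$ for
$\omega\leq m<\lambda$.

By B3 the image $\chi[V]$ contains $H$, so it is either $H$ or $\Gamma$.

\begin{definition}
A base $B$ is \emph{full} if $\chi[V]=\Gamma$. Let $V_0$ be the span of
$N\cup f[G]$. Let $\inv(B)$ consist of the four cardinals
\[
|U|,\quad|Z|,\quad\dim G/G_0,\quad\dim V/V_0,
\]
together with the information whether $B$ is full.
\end{definition}

Since $e_0+e_{k+1}\in H$ and $e_0\notin H$, axiom B5 gives
\[
(*)\qquad\chi[V_0]=H\ \text{ if }G=G_0,\qquad
\chi[V_0]=\Gamma\ \text{ if }G\neq G_0.
\]
In particular, \emph{a base with $G\neq G_0$ is full}.

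\begin{lemma}\label{bases}
\noindent
\begin{enumerate}
\item If $\inv(B)=\inv(B')$, then $B\cong B'$.
\item For all cardinals $\mu\geq2^\lambda$ and $\nu\leq\mu$ there is a
non-full base of cardinality $\mu$ with $U=Z=\mu$ and $\dim V/V_0=\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose bijections $U\to U'$ and $Z\to Z'$. The second induces an
isomorphism $G_0\to G_0'$. As the codimensions agree, it extends to an
isomorphism $G\to G'$, which preserves weights. By B4 this in turn induces
an isomorphism $V_0\to V_0'$ that respects $f$ and the constants. It
respects $\chi$ by B3 and B5.

Choose a basis of a complement of $V_0$ in $V$. If $\chi[V_0]=\chi[V]$,
then by adding elements of $V_0$ we may assume that $\chi$ vanishes on this
basis. Otherwise $\chi[V_0]=H$, and some basis vector $b$ has
$\chi(b)\notin H$. By adding an element of $N$ we get $\chi(b)=e_0$. By
adding elements of $N+\F b$ to the other basis vectors we make $\chi$
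vanish on them. By $(*)$ the same case occurs in $B$ and in $B'$. Matching
the two bases completes the isomorphism.

(2) Let $G$ have basis $\delta[Z]$. Let $V$ be the direct sum of a copy $N$
of $H$, a space with basis $\langle f(g)\mid g\in G\rangle$, and a space of
dimension $\nu$. Define $\chi$ by B3 and B5 on the first two summands, and
let it vanish on the third.
\end{proof}

\begin{notation}
A \emph{cell} is an element $a=(p,z_0,\dots,z_{n-1})$ of
$U^2\times Z^n$. A \emph{line} is an element of $U^2\times Z^{n-1}$. In
both cases we say that it lies \emph{over} its component $p\in U^2$. For
$i<n$ let $a^i$ be the line obtained from $a$ by deleting $z_i$. Whenever a
cell $a$ is under discussion, $z_i$ denotes its $i$th coordinate from $Z$.
\end{notation}

Recall that a \emph{torsor} for a group is a non-empty set on which the
group acts freely and transitively.

\begin{definition}\label{theory}
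The theory $T=T_{\lambda,n}$ has the sorts and axioms of a base, and further
sorts $S_{i,m}$, $X$ and $Y_m$ for $i<n$ and $m<\lambda$. The language
contains the projections and the actions needed to state the following
axioms.
\begin{enumerate}
\item[T1] $S_{i,m}$ is the disjoint union of $G$-torsors $S_{i,m}(\ell)$,
one for each line $\ell$.
\item[T2] $X$ is the disjoint union of $V$-torsors $X(a)$, one for each
cell $a$.
\item[T3] $Y_m$ is the disjoint union of $V$-torsors $Y_m(a,\bar s)$, one
for each cell $a$ and each $\bar s\in\prod_{i<n}S_{i,m}(a^i)$.
\item[T4] For each $i<n$ there is a function $Z\times Y_m\to Y_m$, written
$(z,y)\mapsto\sigma_{i,z}y$. It maps $Y_m(a,\bar s)$ into
$Y_m(a,\bar s')$, where $\bar s'$ is obtained from $\bar s$ by adding
$\delta(z)$ to $s_i$. The maps $\sigma_{i,z}$ are involutions. They commute
with each other and with the action of $V$.
\item[T5] There is a function $\theta_m(x,y)\in\Gamma$, defined when
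$x\in X(a)$ and $y\in Y_m(a,\bar s)$ for the same cell $a$. For $v,w\in V$,
\[
\theta_m(x+w,\,y+v)=\theta_m(x,y)+\chi(v)+\chi_m(w)\,e_0.
\]
\item[T6] For such $x$ and $y$,
\[
\theta_m(x,\sigma_{i,z}y)=
\begin{cases}
\theta_m(x,y)+e_0&\text{if }z=z_i,\\
\theta_m(x,y)&\text{otherwise.}
\end{cases}
\]
\end{enumerate}
A model of $T$ is \emph{full} if its base is.
\end{definition}

The language has cardinality $2^\lambda$, and so every model has
cardinality at least $2^\lambda$. Apart from the constants $v_h$ there are
only $\lambda$ symbols.

\begin{notation}
Given a base, fix a complement $G_1$ of $G_0$ in $G$. For $g\in G$ and
$z\in Z$ let $\langle g,z\rangle\in\F$ be the coefficient of $\delta(z)$ in
the $G_0$-component of $g$. This pairing is not in the language.
\end{notation}

By T4, the maps $\sigma_{i,z}$ generate an action
$\bar g\mapsto\sigma_{\bar g}$ of $G_0^n$ on $Y_m$. The map
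$\sigma_{\bar g}$ is an isomorphism of $V$-torsors from $Y_m(a,\bar s)$
onto $Y_m(a,\bar s+\bar g)$. Axioms T5 and T6 combine to give, for
$\bar g\in G_0^n$,
\begin{equation}\label{eq:theta}
\theta_m(x+w,\,\sigma_{\bar g}y+v)=\theta_m(x,y)+\chi(v)+
\Bigl(\chi_m(w)+\sum_{i<n}\langle g_i,z_i\rangle\Bigr)e_0.
\end{equation}

\begin{definition}\label{MR}
Let $B$ be a base and $R\subseteq U^2$. For a cell $a$ over $p$, put
$c_R(a)=e_0$ if $p\in R$, and $c_R(a)=0$ otherwise. Write $c_R(a)_m\in\F$
for its $m$th coordinate. The structure $M(B,R)$ has base $B$ and
\[
S_{i,m}(\ell)=\{\ell\}\times G,\quad X(a)=\{a\}\times V,\quad
Y_m=\{(a,\bar g,v)\mid\bar g\in G^n,\ v\in V\}.
\]
The element $(a,\bar g,v)$ lies in $Y_m(a,\bar s)$ for $s_i=(a^i,g_i)$.
The groups act by translation on the last coordinate, $\sigma_{i,z}$ adds
$\delta(z)$ to $g_i$, and
\[
\theta_m\bigl((a,w),(a,\bar g,v)\bigr)=\chi(v)+
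\Bigl(c_R(a)_m+\chi_m(w)+\sum_{i<n}\langle g_i,z_i\rangle\Bigr)e_0.
\]
\end{definition}

Axioms T1--T6 are immediate from these formulas. So $M(B,R)$ is a model of
$T$, and it has the same cardinality as $B$.

\begin{remark}\label{onesorted}
To obtain a one-sorted theory, replace the sorts by disjoint unary
predicates and put no structure on the remaining elements. The number of
remaining elements is then one more cardinal invariant. None of the counts
or arguments below is affected.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A sufficient condition for isomorphism}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We first describe the idea. Fix $x\in X(a)$. As $y$ runs over a torsor
$Y_m(a,\bar s)$, the value $\theta_m(x,y)$ runs over a coset of $\chi[V]$.
In a full model this coset is all of $\Gamma$ and carries no information.
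In a non-full model it is $H$ or $H+e_0$, so it carries one bit.

Changing $x$ changes the resulting sequence of $\lambda$ bits by an
arbitrary element of $H$. Thus one bit per cell remains. Changing the point
of $S_{i,m}(\ell)$ changes bits at finitely many cells of the line $\ell$.
As there are $\lambda$ values of $m$, we can correct $\lambda$ cells on
every line. Whether this suffices to correct all cells depends only on the
size of $Z$.

\begin{definition}
Let $M\models T$ and $p\in U^2$. A \emph{frame over $p$} is a choice of
$x_a\in X(a)$ for every cell $a$ over $p$, and of
$s_{i,m,\ell}\in S_{i,m}(\ell)$ for all $i$, $m$ and every line $\ell$ over
$p$. We then write $\bar s_{a,m}=\langle s_{i,m,a^i}\mid i<n\rangle$.

The frame is \emph{flat} if for every cell $a$ over $p$ and every
$m<\lambda$ there is $y\in Y_m(a,\bar s_{a,m})$ with $\theta_m(x_a,y)=0$.
The pair $p$ is \emph{flat in $M$} if there is a flat frame over $p$.
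\end{definition}

Isomorphisms preserve flatness of pairs. In a full model every frame is
flat, by T5.

\begin{theorem}\label{flat}
Let $M\models T$ have base $B$. If every $p\in U^2$ is flat in $M$, then
$M\cong M(B,\emptyset)$.
\end{theorem}

\begin{proof}
Choose a flat frame over each $p$. For every cell $a$, every $m<\lambda$
and every $\bar g\in G_1^n$, choose
\[
y_{a,m,\bar g}\in Y_m(a,\bar s_{a,m}+\bar g)\quad\text{with}\quad
\theta_m(x_a,y_{a,m,\bar g})=0.
\]
If $G_1=0$, this is possible because the frames are flat. If $G_1\neq0$,
then $B$ is full by $(*)$, and it is possible by T5.

Define a map from $M(B,\emptyset)$ to $M$ as follows. It is the identity on
$B$, and for $\bar g^0\in G_0^n$ and $\bar g^1\in G_1^n$,
\begin{align*}
(\ell,g)&\mapsto s_{i,m,\ell}+g&&\text{on }S_{i,m},\\
(a,w)&\mapsto x_a+w&&\text{on }X,\\
(a,\bar g^0+\bar g^1,v)&\mapsto\sigma_{\bar g^0}\,y_{a,m,\bar g^1}+v
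&&\text{on }Y_m.
\end{align*}
This map sends each torsor isomorphically onto the corresponding torsor of
$M$. So it is a bijection which respects the projections and the actions.
It commutes with the maps $\sigma_{i,z}$ by T4. Finally, comparing
\eqref{eq:theta} with the formula in Definition~\ref{MR} shows that it
preserves each $\theta_m$.
\end{proof}

\begin{corollary}\label{full}
A full model of $T$ is determined up to isomorphism by the invariants of
its base. Hence there are at most $|\beta|+\aleph_0$ full models of
cardinality $\aleph_\beta$.
\end{corollary}

\begin{proof}
Use Theorem~\ref{flat} and Lemma~\ref{bases}(1). There are
$|\beta|+\aleph_0$ cardinals $\leq\aleph_\beta$.
\end{proof}

\begin{corollary}\label{complete}
$T$ is complete.
\end{corollary}

\begin{proof}
Let $M\models T$ and $\nu\geq\|M\|$. To the elementary diagram of $M$ add
$\nu$ distinct new constants in each of $U$ and $Z$. Add also constants
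$g_\xi\in G$ and $w_\xi\in V$ for $\xi<\nu$. For all $k<\omega$ and
$h\in H$ add axioms saying that
\begin{itemize}
\item no non-empty sum of distinct $g_\xi$ has weight $k$, and
\item no non-empty sum of distinct $w_\xi$ equals $v_h$ plus a sum of $k$
values of $f$.
\end{itemize}
A finite set of these axioms mentions only numbers $k$ below some $r$. We
satisfy it in $M$ by interpreting the $g_\xi$ as sums over pairwise
disjoint $r$-element subsets of $\delta[Z]$, and the $w_\xi$ as sums over
pairwise disjoint $r$-element subsets of $f[G]$.

So $M$ has an elementary extension of cardinality $\nu$ in which all four
cardinal invariants equal $\nu$. This extension is full by $(*)$. By
Corollary~\ref{full}, any two models of $T$ have isomorphic elementary
extensions.
\end{proof}

It remains to determine which pairs are flat in a non-full model.

\begin{definition}
An \emph{$i$-line} of $Z^n$ is a subset obtained by fixing all coordinates
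except the $i$th. A function $t:Z^n\to\F$ is \emph{thin} if
$t=t_0+\dots+t_{n-1}$, where each $t_i$ is non-zero at no more than
$\lambda$ points of any $i$-line.
\end{definition}

Let $M$ be non-full, so that $\chi[V]=H$ and $G=G_0$. Fix $p\in U^2$ and a
frame over $p$. For a cell $a$ over $p$ define $c(a)\in\Gamma$ by
\[
c(a)_m=\phi\bigl(\theta_m(x_a,y)\bigr),\qquad
\text{where }y\in Y_m(a,\bar s_{a,m}).
\]
By T5 the right hand side does not depend on $y$. Also by T5, it is zero
iff $\theta_m(x_a,y)=0$ for some $y$ in this torsor. So the frame is flat
iff $c(a)=0$ for all $a$. The \emph{twist} of the frame is the function
\[
t:Z^n\to\F,\qquad t(\bar z)=\phi\bigl(c(p,\bar z)\bigr).
\]

\begin{lemma}\label{twist}
Let $M$ be non-full, and let $t$ be the twist of some frame over $p$. Then
$p$ is flat in $M$ iff $t$ is thin.
\end{lemma}

\begin{proof}
The frames over $p$ are exactly those of the form $x_a+w_a$,
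$s_{i,m,\ell}+g_{i,m,\ell}$, with $w_a\in V$ and $g_{i,m,\ell}\in G=G_0$.
Given the elements $g_{i,m,\ell}$, define $\gamma_i(a)\in\Gamma$ by
\[
\gamma_i(a)_m=\langle g_{i,m,a^i},z_i\rangle.
\]
Apply $\phi$ to \eqref{eq:theta}. Since $\phi(e_0)=1$ and $\phi\circ\chi=0$,
the new frame has $c(a)+\chi(w_a)+\sum_i\gamma_i(a)$ in place of $c(a)$.
So it is flat iff
\begin{equation}\label{eq:flat}
c(a)+\sum_{i<n}\gamma_i(a)=\chi(w_a)\qquad\text{for all cells }a
\text{ over }p.
\end{equation}
Since $\chi[V]=\ker\phi$, suitable elements $w_a$ exist iff
\begin{equation}\label{eq:thin}
t(\bar z)=\sum_{i<n}\phi\bigl(\gamma_i(p,\bar z)\bigr)
\qquad\text{for all }\bar z\in Z^n.
\end{equation}

Suppose \eqref{eq:thin} holds. Fix $i$ and a line $\ell$ over $p$. If
$a^i=\ell$ and $\gamma_i(a)\neq0$, then $\delta(z_i)$ occurs in
$g_{i,m,\ell}$ for some $m<\lambda$. Each $g_{i,m,\ell}$ has finite weight,
so there are at most $\lambda$ such cells $a$. Hence $t$ is thin.

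Conversely, suppose $t=\sum_it_i$ witnesses that $t$ is thin. Fix $i$ and
$\ell$. Let $D$ be the set of $i$th coordinates of those cells
$a=(p,\bar z)$ for which $a^i=\ell$ and $t_i(\bar z)=1$. Choose an
injection $z\mapsto m(z)$ from $D$ into $\lambda$. Put
$g_{i,m(z),\ell}=\delta(z)$ for $z\in D$, and $g_{i,m,\ell}=0$ for all
other $m$. Then $\gamma_i(p,\bar z)$ is some $e_m$ if $t_i(\bar z)=1$, and
is $0$ otherwise. Therefore $\phi(\gamma_i(p,\bar z))=t_i(\bar z)$, and
\eqref{eq:thin} holds.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Stepping up to many models}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The formula for $I(\mu,T)$ in Theorem~\ref{main} is the conjunction of two
statements.

\begin{theorem}\label{few}
If $2^\lambda\leq\mu=\aleph_\beta<\lambda^{+n}$, then
$I(\mu,T)=|\beta|+\aleph_0$.
\end{theorem}

\begin{theorem}\label{lots}
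If $\mu\geq2^\lambda+\lambda^{+n}$, then $I(\mu,T)=2^\mu$.
\end{theorem}

Both rest on Kuratowski's characterization of the alephs \cite{Ku}, in
which each new dimension pays for one more cardinal. We include its proof.

\begin{lemma}[Kuratowski]\label{kur}
The following are equivalent for a set $Z$ and $1\leq n<\omega$.
\begin{enumerate}
\item $|Z|<\lambda^{+n}$.
\item $Z^n$ can be partitioned into sets $E_0,\dots,E_{n-1}$ such that each
$E_i$ meets every $i$-line in at most $\lambda$ points.
\end{enumerate}
\end{lemma}

\begin{proof}
$(1)\Rightarrow(2)$ is proved by induction on $n$. The case $n=1$ is
trivial. For $n>1$ identify $Z$ with a cardinal $\leq\lambda^{+(n-1)}$. For
$z\in Z$ the set $I_z=\{z'\mid z'\leq z\}$ has cardinality less than
$\lambda^{+(n-1)}$. Fix a partition of $I_z^{n-1}$ as in (2).

Given $\bar z\in Z^n$, let $j$ be least such that $z_j$ is the maximum of
$\bar z$. Deleting $z_j$ leaves a tuple in $I_{z_j}^{n-1}$. This tuple lies
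in the piece attached to one of the remaining coordinates $i\neq j$. Put
$\bar z$ into $E_i$. On a given $i$-line, each $j\neq i$ accounts for at
most $\lambda$ points of $E_i$.

$(2)\Rightarrow(1)$. Suppose $|Z|\geq\lambda^{+n}$, and choose
$Z_i\subseteq Z$ with $|Z_i|=\lambda^{+(i+1)}$ for $i<n$. We choose
$z_{n-1},\dots,z_0$ in this order, with $z_i\in Z_i$, so that
\[
Z_0\times\dots\times Z_{i-1}\times\{(z_i,\dots,z_{n-1})\}
\]
is disjoint from $E_i$. At step $i$ only $\lambda^{+i}$ many $i$-lines are
involved, and each rules out at most $\lambda$ values of $z_i$. So the
choice is possible. The resulting tuple belongs to no $E_i$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{few}]
Let $M\models T$ have cardinality $\mu$ and base $B$. By Lemma~\ref{kur}
every function $t:Z^n\to\F$ is thin: let $t_i$ agree with $t$ on $E_i$ and
vanish elsewhere. So if $M$ is not full, then every $p$ is flat by
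Lemma~\ref{twist}. If $M$ is full, every $p$ is flat as well.

By Theorem~\ref{flat} and Lemma~\ref{bases}(1), $M$ is determined by
$\inv(B)$. This gives $I(\mu,T)\leq|\beta|+\aleph_0$. For the reverse
inequality use the models $M(B,\emptyset)$, where $B$ is given by
Lemma~\ref{bases}(2) and $\nu$ ranges over the cardinals $\leq\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lots}]
By Lemma~\ref{bases}(2), fix a non-full base $B$ of cardinality $\mu$ with
$U=Z=\mu$. For $R\subseteq U^2$, consider in $M(B,R)$ the frame over $p$
given by $x_a=(a,0)$ and $s_{i,m,\ell}=(\ell,0)$. For this frame
$c(a)=c_R(a)$. So its twist is constantly $1$ if $p\in R$, and constantly
$0$ otherwise.

The constant function $0$ is thin. The constant function $1$ is not thin:
the supports of the functions $t_i$ would cover $Z^n$, contradicting
Lemma~\ref{kur}. By Lemma~\ref{twist},
\[
R=\{p\in U^2\mid p\text{ is not flat in }M(B,R)\}.
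\]
Therefore $M(B,R)\cong M(B,R')$ implies $(U,R)\cong(U,R')$. There are
$2^\mu$ non-isomorphic binary relations on $\mu$. Since $|T|\leq\mu$, there
are at most $2^\mu$ models of cardinality $\mu$.
\end{proof}

The models just constructed are locally indistinguishable. The next
proposition is not needed for Theorem~\ref{main}. It explains why the
relation $R$ is not detected by omitting types.

\begin{proposition}\label{equiv}
Let $n\geq2$, let $B$ be a non-full base and let $R\subseteq U^2$. Then
$M(B,R)$ and $M(B,\emptyset)$ are
$L_{\infty,\lambda^{+(n-1)}}$-equivalent.
\end{proposition}

\begin{proof}
Let $Z'\subseteq Z$ with $|Z'|<\lambda^{+(n-1)}$. A cell or line is
\emph{from $Z'$} if all its $Z$-coordinates are in $Z'$. A \emph{solution
on $Z'$} consists of elements $g_{i,m,\ell}$ in the span of $\delta[Z']$,
for the lines $\ell$ from $Z'$, and elements $w_a\in V$, for the cells $a$
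from $Z'$. We require the equation in \eqref{eq:flat} to hold for these
cells, with $c=c_R$.

A solution defines a partial isomorphism from $M(B,\emptyset)$ to $M(B,R)$.
It is the identity on $B$, and on the torsors over lines and cells from
$Z'$ it is given by
\begin{gather*}
(\ell,g)\mapsto(\ell,g+g_{i,m,\ell}),\qquad(a,w)\mapsto(a,w+w_a),\\
(a,\bar g,v)\mapsto
\bigl(a,\bar g+\langle g_{i,m,a^i}\mid i<n\rangle,v\bigr).
\end{gather*}
There is a solution on $\emptyset$. So it suffices to extend a solution on
$Z'$ to any $Z''\supseteq Z'$ of cardinality less than $\lambda^{+(n-1)}$.

Call a cell or line \emph{new} if it is from $Z''$ but not from $Z'$. Fix a
partition of $(Z'')^{n-1}$ as in Lemma~\ref{kur}. For a new cell $a$, let
$j$ be least with $z_j\not\in Z'$. Applying the partition to the other
$n-1$ coordinates assigns to $a$ a direction $i\neq j$. The line $a^i$ is
new. Moreover, for each $i$ and each new line $\ell$, at most $\lambda$
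cells with $a^i=\ell$ are assigned the direction $i$.

As in the proof of Lemma~\ref{twist}, choose $g_{i,m,\ell}$ for the new
lines $\ell$ so that, when $a^i$ is new, $\phi(\gamma_i(a))$ equals
$\phi(c_R(a))$ if $a$ is assigned $i$, and equals $0$ otherwise. If $a$ is
new but $a^i$ is not, then $z_i\notin Z'$, and so $\gamma_i(a)=0$. Thus
$c_R(a)+\sum_i\gamma_i(a)\in H$ for every new cell $a$, and we can choose
$w_a$. The old cells lie only on old lines, so their equations still hold.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The classical dividing lines}\label{s:lines}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now show that $T$ is on the structure side of every dividing line in
Theorem~\ref{maingap}. Together with Corollary~\ref{complete} and
Theorems~\ref{few} and~\ref{lots}, this proves Theorem~\ref{main}.

\begin{theorem}\label{lines}
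$T_{\lambda,n}$ is superstable, does not have DOP, and is shallow. If
$n\geq3$, it does not have OTOP.
\end{theorem}

\begin{proof}
Let $T_1$ be $T$ together with a new constant $v^*\in V$ and axioms saying
that $\chi(v^*)=e_0$. The reducts of models of $T_1$ are the full models of
$T$. By Corollary~\ref{full} there are at most
$|\beta|+\aleph_0<2^{\aleph_\beta}$ of them in $\aleph_\beta$. So $T$ is
superstable by Fact~\ref{many}(1).

An $\aleph_\epsilon$-saturated model of $T$ contains an element of $G$
which has no finite weight. So it is full by $(*)$. By
Corollary~\ref{full} and Fact~\ref{many}(2), $T$ does not have DOP and is
shallow.

Let $n\geq3$, and suppose that a type $q$ witnesses OTOP. Then the formula
$\psi(\bar y,\bar z)=\exists\bar x\bigwedge q$ linearly orders arbitrarily
long sequences in models of $T$.

Force with the usual $\lambda^+$-closed collapse of $2^\lambda$ to
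$\lambda^+$. No subset of $\lambda$ is added, so $\Gamma$, $\phi$ and $H$
are unchanged. Hence in the extension $T$ is again the theory
$T_{\lambda,n}$ defined from $\phi$, and there $|T|=2^\lambda=\lambda^+$.
Satisfaction of $\psi$ in a given structure is absolute, so $\psi$ still
orders arbitrarily long sequences. By Fact~\ref{many}(3), the extension
satisfies $I(\lambda^{++},T)=2^{\lambda^{++}}$. But
$\lambda^{++}<\lambda^{+n}$, so Theorem~\ref{few}, applied in the
extension, gives $I(\lambda^{++},T)\leq\lambda$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(1) Let $2^\lambda=\lambda^{+j}$ and $T=T_{\lambda,j+k+1}$. If
$\aleph_\beta<\lambda^{+\omega}$, then $|\beta|+\aleph_0\leq\lambda<|T|$.
Now apply Theorem~\ref{main}.

(2) Assume GCH, and let $T=T_{\aleph_0,k+3}$. Then $|T|=\aleph_1$, and $T$
satisfies the hypothesis of Conjecture~\ref{conj}(a). It has only countably
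many models in $\aleph_{k+2}$, and $\aleph_{k+2}>\beth_k(|T|)$.

It remains to see that $T$ does not have few models. Given $\gamma$, take a
cardinal $\nu\geq|\gamma|+\aleph_\omega$, and let $\alpha$ be the ordinal
sum $\nu+\gamma+1$. Then $|\alpha|=\nu$. Since $\aleph_\nu\geq\nu$,
\[
I(\aleph_\alpha,T)=2^{\aleph_\alpha}>\aleph_\alpha>\nu^{+\gamma}
=\beth_\gamma(|\alpha|+|T|).\qedhere
\]
\end{proof}

\begin{remark}
The theory $T_{\aleph_0,n}$ is a countable theory with continuum many
elements named. So the failure of the Main Gap already occurs when one
counts the models of a countable theory over a fixed set of parameters of
size $2^{\aleph_0}$.
\end{remark}

In our examples the passage from few to many models occurs finitely many
cardinals above $|T|$, as it does in the theory of excellent classes
\cite{Sh87}. This suggests the following corrected form of
Conjecture~\ref{conj}(b).

\begin{question}
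Let $T$ be a complete theory. Is it true that either $T$ has few models, or
$I(\mu,T)=2^\mu$ for all $\mu\geq\beth_\omega(|T|)$?
\end{question}

By Corollary~\ref{cor}(2), the cardinal $\beth_\omega(|T|)$ cannot be
replaced here by any $\beth_k(|T|)$ with $k<\omega$.

\end{document}
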